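\documentclass{amsproc}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\St}{{\rm St}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Spec}{{\rm Spec \,}}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{Injective stability for $K_1$ of singular affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the map $SL_n(A)/E_n(A) \to SK_1(A)$ is injective for
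$n \ge \max\{d,3\}$ whenever $A$ is an affine algebra of dimension $d$ over an
algebraically closed field. No condition is imposed on the singularities of $A$
or on the characteristic. For smooth algebras in which $d!$ is invertible, this
is a theorem of Fasel, Rao and Swan. We also remove the regularity hypothesis
from the stability theorem of Rao and van der Kallen over perfect $C_1$ fields.
As applications, we obtain the same bounds relative to an arbitrary ideal and
the bijectivity of the Vaserstein symbol for singular threefolds.
\end{abstract}

\maketitle

\section*{Introduction}
An invertible matrix over a commutative ring has trivial class in $K_1$ exactly
when it becomes a product of elementary matrices after one enlarges it by an
identity block. The injective stability problem asks for the sizes at which
this enlargement is unnecessary. For a Noetherian ring $A$ of dimension $d$,
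the theorems of Bass \cite{Bass} and Vaserstein \cite{Vas} say that the map
\begin{equation}\label{eqn:stab}
SL_n(A)/E_n(A) \to SK_1(A)
\end{equation}
is surjective for $n \ge d+1$ and injective for $n \ge d+2$.

Better bounds are known for smooth affine algebras over special fields.
Rao and van der Kallen \cite{RvdK} lowered the bound for injectivity to $d+1$
over perfect $C_1$ fields. Fasel, Rao and Swan \cite[Corollary~7.7]{FRS}
lowered it to $d$ over algebraically closed fields, assuming that $d \ge 3$ and
that $d!$ is invertible. These results now have symplectic, relative and real
variants (see \cite{BR}, \cite{Gupta}, \cite{Ban}, \cite{BC} and
\cite[Remark~4.12]{BFL}).

In these works, the improved bounds are obtained under a regularity hypothesis.
One joins the given matrix to the identity by a polynomial path, and then uses
the theorem of Vorst \cite{Vorst} that such a path over a regular affine
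algebra is elementary. The last statement is false for singular algebras, since
$NK_1$ need not vanish. To our knowledge, it has remained open whether the
improved bounds themselves require regularity. The purpose of this paper is to
show that they do not.

\subsection{Stability for singular algebras}
By an affine algebra over a field, we mean a finitely generated commutative
algebra. It need not be normal, reduced or equidimensional. Our main result is
the following.

\begin{thm}\label{thm:Main-1}
Let $A$ be an affine algebra of dimension $d$ over an algebraically closed
field. Then the map \eqref{eqn:stab} is injective for all
$n \ge \max\{d,3\}$. Equivalently,
\[
SL_n(A) \cap E(A) = E_n(A).
\]
\end{thm}

For singular algebras, this improves Vaserstein's bound by two. For smooth
algebras, it removes the restriction on the characteristic in \cite{FRS}.

A part of the proof also gives the theorem of Rao and van der Kallen for
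singular algebras. We leave out the finite fields, where the assertion already
follows from the stable range estimates of Suslin and Vaserstein \cite{SV}.

\begin{thm}\label{thm:Main-2}
Let $A$ be an affine algebra of dimension $d$ over an infinite perfect $C_1$
field. Then the map \eqref{eqn:stab} is bijective for all
$n \ge \max\{d+1,3\}$.
\end{thm}

\subsection{Relative $K_1$ and the Vaserstein symbol}
One reason to allow singularities is that the $K_1$-group of an ideal is
computed by doubling the ring along that ideal. The double is usually not
normal, even if the ring is smooth. Our theorems apply to it directly.

\begin{cor}\label{cor:Rel}
Let $A$ and $n$ be as in Theorem~\ref{thm:Main-1} or Theorem~\ref{thm:Main-2}.
\begin{enumerate}
\item
$SL_n(A,I) \cap E(A,I) = E_n(A,I)$ for every ideal $I \subset A$.
\item
$E_n(A)$ is the commutator subgroup of $GL_n(A)$.
\end{enumerate}
\end{cor}

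Relative stability results for regular algebras can be found in \cite{Ban} and
\cite{BC}. The next application concerns the symbol of \cite[\S~5]{SV}, which
takes values in the elementary symplectic Witt group $W_E(A)$. Its regular case
is \cite[Corollary~3.5]{RvdK}.

\begin{cor}\label{cor:Vas}
Let $A$ be an affine algebra of dimension three over an infinite perfect $C_1$
field. Then the Vaserstein symbol ${\rm Um}_3(A)/E_3(A) \to W_E(A)$ is
bijective.
\end{cor}

We do not claim that the bound in Theorem~\ref{thm:Main-1} is optimal. Our
argument is also limited to free modules, and leaves the following open.

\begin{ques}
Let $A$ be as in Theorem~\ref{thm:Main-1} and let $M$ be a projective
$A$-module of rank at least $\max\{d,3\}$. Is every automorphism of $M$ with
trivial class in $K_1(A)$ a product of transvections?
\end{ques}

\subsection{Outline of the proofs}
Let $\sigma \in SL_n(A) \cap E(A)$. We construct a polynomial path from the
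identity to $\sigma$ which is elementary near the singular locus by its very
construction. Vorst's theorem takes care of the smooth locus, and Suslin's
local-global principle then shows that the path is elementary.

We choose a hypersurface $\Spec(B)$ containing the singular locus. By induction
on the dimension, $\sigma$ is elementary on a neighborhood of $\Spec(B)$. A
factorization on this neighborhood defines an $\A^1$-homotopy class which is
supported in the smooth locus. We show in \S~\ref{sec:Supp} that the desired
path exists if this class is trivial, and that its triviality can be tested
stably. The first step is based on the patching method of Quillen
\cite{Quillen} and Suslin \cite{Suslin-SL}. The second is a version with
supports of the divisibility arguments in \cite{FRS}, \cite{Fasel} and
\cite{BFL}.

The remaining problem is to choose the factorization so that its class is
stably trivial. This choice is governed by $K_2(B)$, and when $n = d$ we are
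one step below the range of surjective stability for this group. In
\S~\ref{sec:K2}, we use a Milnor square to show that the missing part of
$K_2(B)$ comes from Suslin's completions of factorial rows. In
\S~\ref{sec:Proofs}, we show that the contribution of this part is killed by
$n!$, while it lies in a torsion-free group. This completes the proof.

\section{Recollection of unstable $K$-theory}\label{sec:Prelim}
In this section, we set up the notation and state the classical results that we
shall use. All rings are commutative, $k$ is an infinite perfect field and
$n \ge 3$ is a fixed integer.

\subsection{Elementary and Steinberg groups}
We embed $SL_m$ in $SL_{m+1}$ as the upper left block. The subgroup $E_n(R)$,
generated by the matrices $e_{ij}(a)$, is normal in $GL_n(R)$ by
\cite{Suslin-SL}. We shall say that a ring $R$ is {\it $n$-injective} if
$SL_n(R) \cap E(R) = E_n(R)$.

We let $\St(R)$ be the stable Steinberg group, with generators $x_{ij}(a)$, and
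let $\phi\colon \St(R) \to E(R)$ be the canonical map. Its kernel $K_2(R)$ is
central \cite[\S~5]{Milnor}. We let $H_n(R) \subset \St(R)$ be the subgroup
generated by the $x_{ij}(a)$ with $i,j \le n$, so that $\phi(H_n(R)) = E_n(R)$.

For an ideal $I \subset R$, we write $SL_n(R,I)$ and $\St(R,I)$ for the kernels
of reduction modulo $I$. The latter is the normal closure of the elements
$x_{ij}(a)$ with $a \in I$. We let $E_n(R,I)$ be the normal closure in $E_n(R)$
of the $e_{ij}(a)$ with $a \in I$, and $E(R,I)$ the union of these groups.

\begin{thm}$($\cite{Vas}, \cite[Theorem~1]{vdK}$)$\label{thm:Classical}
Let $m \ge 3$ and let $R$ be a Noetherian ring of dimension at most $m-2$. Then
$R$ is $m$-injective and $K_2(R) \subset H_m(R)$.
\end{thm}

\begin{lem}\label{lem:Radical}
Let $I$ be an ideal contained in the Jacobson radical of $R$.
\begin{enumerate}
\item
$SL_m(R,I) = E_m(R,I)$ for $m \ge 3$. In particular, every element of
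$SL_n(R,I)$ lifts to $H_n(R) \cap \St(R,I)$.
\item
$K_2(R) \cap \St(R,I) \subset H_n(R)$.
\item
$R$ is $n$-injective if $R/I$ is so.
\end{enumerate}
\end{lem}
\begin{proof}
The diagonal entries of a matrix in $SL_m(R,I)$ are units, so (1) follows from
Gaussian elimination and the relative Whitehead lemma. The group in (2) is
generated by Dennis--Stein symbols \cite[Theorem~2.1]{DS}, and these are words
in $x_{12}$ and $x_{21}$. Part (3) follows from (1) because
$E_n(R) \to E_n(R/I)$ is surjective.
\end{proof}

The first two parts of the next theorem are due to Suslin
\cite[\S~3]{Suslin-SL}. The third is due to Vorst \cite[Theorem~3.3]{Vorst},
and to Suslin for polynomial rings.

\begin{thm}\label{thm:SV}
Let $R$ be a ring and $m \ge 3$.
\begin{enumerate}
\item
Let $g \in SL_m(R[T])$ with $g(0) = 1$. If $g$ lies in $E_m(R_\fm[T])$ for
every maximal ideal $\fm \subset R$, then $g \in E_m(R[T])$.
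\item
Let $s \in R$ and $g \in E_m(R_s[T])$ with $g(0) = 1$. For all $N \gg 0$, the
matrix $g(s^NT)$ is the image of some $g' \in E_m(R[T])$ with $g'(0) = 1$.
\item
If $R$ is a smooth $k$-algebra, then every $g \in SL_m(R[T])$ with $g(0) = 1$
lies in $E_m(R[T])$. In particular, $SL_m(P) = E_m(P)$ for every polynomial
ring $P$ over $k$.
\end{enumerate}
\end{thm}

\subsection{Suslin's matrix}\label{sec:Suslin}
For $m \ge 3$, let $Q_m$ be the smooth affine quadric over $k$ whose points are
the pairs $(x,y)$ of a row and a column of length $m+1$ with $xy = 1$. We let
$e = (0, \ldots, 0, 1)$ and take $* = (e, e^t)$ as the base point. We write
$Q_m(R,I)$ for the set of $R$-points congruent to $*$ modulo $I$. The group
$SL_{m+1}$ acts on $Q_m$ by $(x,y) \cdot g = (xg, g^{-1}y)$, and the orbit map
\[
q\colon SL_{m+1} \to Q_m, \qquad q(g) = * \cdot g,
\]
is an $SL_m$-torsor.

Suslin \cite[Theorem~2]{Suslin-SF} showed that if $(x_1, \ldots, x_{m+1})$ is a
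unimodular row over any ring, then $(x_1, \ldots, x_m, x_{m+1}^{m!})$ is a row
of a matrix of determinant one. We apply this to the coordinate ring of $Q_m$
and multiply the resulting matrix on the left by the inverse of its value at
$*$. This gives a morphism
\begin{equation}\label{eqn:beta}
\beta\colon Q_m \to SL_{m+1}, \qquad \beta(*) = 1, \qquad
e\beta(x,y) = (x_1, \ldots, x_m, x_{m+1}^{m!}).
\end{equation}
We fix such a morphism for each $m$ and put $\psi = q \circ \beta$. This is a
pointed endomorphism of $Q_m$.

Given a $k$-algebra $A$ and an ideal $I$, we shall call $b \in \St(A)$ a
{\it Suslin element for $(A,I)$} if $\phi(b) = \beta(u)$ for some
$u \in Q_n(A,I)$. Such elements are preserved by homomorphisms of pairs.

\section{$K_2$ below the stable range}\label{sec:K2}
We assume in this section that $k$ is algebraically closed. Our goal is to
describe $K_2$ of a reduced affine algebra of dimension at most $n-1$ in terms
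of $H_n$ and Suslin elements. We first treat algebras with $n$ generators, and
then reduce the general case to this one.

\subsection{Algebras with $n$ generators}
The proof of the following lemma adapts Suslin's method of making a unimodular
row factorial. This method was applied to relative rows in \cite{RvdK}.

\begin{lem}\label{lem:Hyper}
Let $P = k[z_1, \ldots, z_n]$ and let $\fa \subset P$ be a non-zero ideal. Then
every $\xi \in K_2(P/\fa)$ is the image of a product $wb$, where
$w \in H_n(P)$ and $b$ is a Suslin element for $(P, \fa)$.
\end{lem}
\begin{proof}
Since $\dim(P/\fa) \le n-1$, Theorem~\ref{thm:Classical} allows us to lift
$\xi$ to an element $\gamma \in H_{n+1}(P)$. Then
$\phi(\gamma) \in SL_{n+1}(P,\fa)$. Let $(a_1, \ldots, a_{n+1})$ be its last
row. For $i \le n$, the following operations replace $\gamma$ by another lift
of $\xi$ in $H_{n+1}(P)$.
\begin{enumerate}
\item[(i)]
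Right multiplication by $x_{n+1,i}(a)$ with $a \in \fa$. This adds $aa_{n+1}$
to $a_i$.
\item[(ii)]
Replacing $\gamma$ by $x_{i,n+1}(-a)\gamma x_{i,n+1}(a)$ with $a \in P$. This
adds $aa_i$ to $a_{n+1}$, and it is allowed because $\xi$ is central.
\end{enumerate}

We claim that these operations can make the last row equal to $e\beta(u)$ for
some $u \in Q_n(P,\fa)$. Put $h = 1 - a_{n+1} \in \fa$. Operation (i) with
$a = -(1+h)a_i$ replaces $a_i$ by $h^2a_i$. We do this for all $i \le n$ and
then add $ha_{n+1}$ to $a_1$. If $h = 0$, the row is now $e$ and we take
$u = *$. We can thus assume that $h \neq 0$ and
\begin{equation}\label{eqn:cong}
a_1 \equiv h, \qquad a_2 \equiv \cdots \equiv a_n \equiv 0 \pmod{h^2}.
\end{equation}

Let $\Omega \subset \A^n$ be the open set where $ha_{n+1} \neq 0$, and let
$\Lambda$ be the space of $n$-tuples $\lambda$ of polynomials of degree at most
one. For a closed point $z \in \Omega$, the 1-jet at $z$ of
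$(a_i + h^2a_{n+1}\lambda_i)_{i \le n}$ takes every value exactly once as
$\lambda$ runs through $\Lambda$. Hence the tuples $\lambda$ for which these
functions vanish at $z$ and have a singular Jacobian matrix there form a subset
of codimension $n+1$. Since $\dim(\Omega) \le n$, a general $\lambda$ has no
such point $z$. We apply (i) with $a = h^2\lambda_i$ for this $\lambda$. The
congruences \eqref{eqn:cong} are preserved, and the ideal
$J = (a_1, \ldots, a_n)$ now defines a finite reduced subscheme of $\Omega$.

By \eqref{eqn:cong}, we have $J = hJ'$, where $J' = (a_1/h, \ldots, a_n/h)$ is
comaximal with $h$. It is also comaximal with $a_{n+1}$, as the row is
unimodular. Therefore $V(J') \subset \Omega$, the ring $P/J'$ is a finite
(possibly empty) product of copies of $k$, and $P/J = P/hP \times P/J'$. We can
thus find $c \in 1 + hP$ with $c^{n!} \equiv a_{n+1} \pmod{J}$. Using (ii), we
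make the last row equal to $(a_1, \ldots, a_n, c^{n!})$.

The row $x = (a_1, \ldots, a_n, c)$ is unimodular. Choose a column $y_0$ with
$xy_0 = 1$ and put $y = e^t + (1-c)y_0$. Then $u = (x,y)$ lies in $Q_n(P,\fa)$,
and the claim follows from \eqref{eqn:beta}.

The matrix $\phi(\gamma)\beta(u)^{-1} \in SL_{n+1}(P,\fa)$ now has last row
$e$. It is therefore of the form $\phi(\epsilon)g$, where $g \in SL_n(P)$ and
$\epsilon$ is a product of elements $x_{i,n+1}(a)$ with $a \in \fa$. By
Theorem~\ref{thm:SV}(3), we can write $g = \phi(w)$ and $\beta(u) = \phi(b)$
with $w \in H_n(P)$ and $b \in \St(P)$. Then $\gamma$ and $\epsilon wb$ differ
by an element of $K_2(P) = K_2(k)$. This element is central and lies in
$H_n(k)$, so we can absorb it in $w$. Since $\epsilon \in \St(P,\fa)$, the
product $wb$ lifts $\xi$.
\end{proof}

\subsection{Reduction via a Milnor square}
We now pass to algebras with any number of generators. The price is an
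injectivity hypothesis, which will be supplied by induction.

\begin{prop}\label{prop:K2}
Let $A$ be a $k$-algebra and $I \subset A$ an ideal such that $B = A/I$ is a
reduced affine algebra of dimension at most $n-1$. Assume that every affine
$k$-algebra of dimension at most $\dim(B)$ is $n$-injective. Then every
$\xi \in K_2(B)$ is the image of a product $wb$, where $w \in H_n(A)$ and $b$
is a Suslin element for $(A,I)$.
\end{prop}
\begin{proof}
We can assume $B \neq 0$. We embed $\Spec(B)$ in a large affine space. Since
$B$ is reduced of dimension less than $n$ and $k$ is algebraically closed, a
general linear projection to $\A^n$ is finite on $\Spec(B)$ and birational onto
its image. We thus get a map $P = k[z_1, \ldots, z_n] \to B$ with non-zero
kernel $\fa$, such that $B$ is finite over $C = P/\fa$ and has the same total
ring of fractions. The conductor $\fc$ of $C \subset B$ contains a non-zero
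divisor of $B$. So we have a Milnor square
\[
\xymatrix@C1.5pc@R1.5pc{
C \ar[r] \ar[d] & B \ar[d] \\
C/\fc^2 \ar[r] & B/\fc^2}
\]
in which $\dim(B/\fc^2) \le n-2$.

We first check that $\St(B,\fc^2)$ lies in the image of $\St(C)$. This group is
generated by the elements $\gamma x_{ij}(aa')\gamma^{-1}$ with
$\gamma \in \St(B)$ and $a, a' \in \fc$. Choose an index $l$ which is larger
than $i$, $j$ and all indices occurring in a word for $\gamma$. By the
Steinberg relations, $\gamma$ normalizes the subgroup generated by the
$x_{rl}(\fc)$ with $r < l$, as well as the subgroup generated by the
$x_{lr}(\fc)$ with $r < l$. Both lie in the image of $\St(C)$. Since
$x_{ij}(aa') = [x_{il}(a), x_{lj}(a')]$, our assertion follows.

By Theorem~\ref{thm:Classical}, the image of $\xi$ in $K_2(B/\fc^2)$ lifts to
some $w_1 \in H_n(B)$. Then $w_1^{-1}\xi \in \St(B,\fc^2)$ is the image of an
element $\delta \in \St(C)$. As $C$ is a subring of $B$, the matrix
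$\phi(\delta) = \phi(w_1)^{-1}$ lies in $SL_n(C) \cap E(C)$. The ring $C$ is
$n$-injective by hypothesis. Hence $\delta = w_2\xi'$ with $w_2 \in H_n(C)$ and
$\xi' \in K_2(C)$. It follows that $\xi$ is the product of an element of
$H_n(B)$ and the image of $\xi'$.

Finally, we lift $P \to B$ to a homomorphism $P \to A$. It takes $\fa$ into
$I$. The proposition now follows from Lemma~\ref{lem:Hyper}, applied to $\xi'$,
and the surjectivity of $H_n(A) \to H_n(B)$.
\end{proof}

\section{Homotopy classes supported in the smooth locus}\label{sec:Supp}
In this section, we fix an affine $k$-algebra $A$ and an element $f \in A$ such
that $A_f$ is smooth over $k$. We let $R = (1+fA)^{-1}A$. We shall attach a
homotopy class to a matrix over $A$ together with a factorization of it over
$R$. We show that the matrix is elementary when this class is trivial, and then
prove a stability theorem for these classes.

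\subsection{The groups $\sG_m$}
For a pointed smooth $k$-scheme $Y$, let $LY$ be its motivic localization. This
is an $\A^1$-invariant Nisnevich sheaf of pointed spaces on smooth $k$-schemes.
For a smooth scheme $X$ and a closed subset $Z \subset X$, we put
\[
\Gamma_Z(X,Y) = {\rm hofiber}\bigl(LY(X) \to LY(X \setminus Z)\bigr).
\]
We then define
\[
\Gamma(Y) = \varinjlim_{s \in 1+fA} \Gamma_{V(s)}(\Spec(A_f), Y), \qquad
\sG_m = \pi_0\Gamma(SL_m), \qquad \sG_\infty = \varinjlim_m \sG_m.
\]

A {\it path} in $Y$ over a $k$-algebra $D$ is a point of $Y(D[T])$, and its end
points are its values at $T = 0$ and $T = 1$. A point $y \in Y(A)$ and a path
$p$ over $R$ from the base point to $y$ determine a class
$[y,p] \in \pi_0\Gamma(Y)$. This class is natural for pointed morphisms in $Y$.

By affine representability (see \cite{Morel} and \cite[\S\S~2, 3.3]{AHW}), the
natural map $SL_m(D[\Delta^\bullet]) \to LSL_m(\Spec(D))$ is a weak equivalence
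for every smooth $k$-algebra $D$. Hence $\Gamma(SL_m)$ is the homotopy fiber of
the homomorphism of simplicial groups
\begin{equation}\label{eqn:Sing}
SL_m(A_f[\Delta^\bullet]) \to SL_m(R_f[\Delta^\bullet]).
\end{equation}
In particular, $\sG_m$ is a group and
$[\sigma,p][\sigma',p'] = [\sigma\sigma',pp']$.

Suppose now that $\sigma \in SL(A)$ and that $\gamma \in \St(R)$ lifts the
image of $\sigma$ in $SL(R)$. There exists $\wt\gamma \in \St(R[T])$ with
$\wt\gamma(0) = 1$ and $\wt\gamma(1) = \gamma$. For instance, one can multiply
all parameters in a word for $\gamma$ by $T$. We let
$[\sigma,\gamma] \in \sG_\infty$ be the class $[\sigma, \phi(\wt\gamma)]$.

\begin{lem}\label{lem:Class}
The class $[\sigma,\gamma]$ is independent of the choice of $\wt\gamma$ and is
multiplicative in the pair $(\sigma,\gamma)$. Moreover,
$[\phi(\gamma),\gamma] = 1$ for every $\gamma \in \St(A)$.
\end{lem}
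\begin{proof}
Put $t = T^2 - T$. Since $\St(R[T]/(t)) = \St(R) \times \St(R)$, two choices of
$\wt\gamma$ differ by an element of $\St(R[T],(t))$. Its image under $\phi$ is
a product of conjugates of matrices $e_{ij}(ta)$. Replacing each $a$ by $Ua$,
where $U$ is a new variable, contracts this loop with its end points fixed.
This proves the independence, and the multiplicativity follows from it. If
$\gamma \in \St(A)$, we can choose $\wt\gamma$ over $A$. The path is then
defined over $A_f$, so its class is trivial.
\end{proof}

\subsection{Patching elementary paths}
The next result takes the place of Vorst's theorem. We split a loop in the
manner of \cite{Quillen}, keeping track of elementary matrices.

\begin{prop}\label{prop:Patch}
Let $\sigma \in SL_n(A)$ and let $p \in E_n(R[T])$ be a path from $1$ to
$\sigma$. If $[\sigma,p] = 1$ in $\sG_n$, then $\sigma \in E_n(A)$.
\end{prop}
\begin{proof}
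By the description \eqref{eqn:Sing}, there is a path $\alpha \in SL_n(A_f[T])$
from $1$ to $\sigma$ such that the loop $\alpha p^{-1}$ is null-homotopic in
$SL_n(R_f[\Delta^\bullet])$. So there is a 2-simplex $g(t_0,t_1,t_2)$ which
equals $1$ on the faces $t_0 = 0$ and $t_1 = 0$, and satisfies
$g(1-T,T,0) = \alpha p^{-1}$. The matrix $h(T,U) = g((1-T)U, TU, 1-U)$ then
satisfies
\[
h(T,0) = h(0,U) = h(1,U) = 1, \qquad h(T,1) = \alpha p^{-1}.
\]
We can choose $s \in 1+fA$ such that $p$ comes from a path in $E_n(A_s[T])$
from $1$ to $\sigma$, and such that $h$ is defined and satisfies these
identities over $A_{fs}$.

Since $A_{fs}$ is smooth, the matrices $h(T,U)$ and $h(T,U+V)h(T,U)^{-1}$ are
elementary by Theorem~\ref{thm:SV}(3). For $N \gg 0$, Theorem~\ref{thm:SV}(2)
therefore gives
\[
h_1 \in E_n(A_f[T,U,V]), \qquad h_2 \in E_n(A_s[T,U])
\]
with $h_1|_{V=0} = 1$ and $h_2|_{U=0} = 1$, whose images over $A_{fs}$ are
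\[
h(T,U+s^NV)h(T,U)^{-1} \qquad \mbox{and} \qquad h(T,f^NU),
\]
respectively. The values of $h_2$ at $T = 0, 1$ are congruent to $1$ modulo $U$
and become $1$ when $f$ is inverted. They therefore become $1$ when we replace
$U$ by $f^MU$ with $M \gg 0$. The same applies to $h_1$ when we replace $V$ by
$s^MV$. After increasing $N$, we can thus assume that $h_1$ and $h_2$ are equal
to $1$ at $T = 0, 1$.

Choose $a, a' \in A$ with $f^Na + s^Na' = 1$, and put
$\ell_1 = h_1(T,f^Na,a')$ and $\ell_2 = h_2(T,a)$. These are loops over $A_f$
and $A_s$, and $\ell_1\ell_2 = \alpha p^{-1}$ over $A_{fs}$. Hence the paths
$\ell_1^{-1}\alpha$ and $\ell_2p$ glue to a path $\tau \in SL_n(A[T])$ from $1$
to $\sigma$. This path is elementary over $A_s$ by construction, and over $A_f$
by Theorem~\ref{thm:SV}(3). We conclude from Theorem~\ref{thm:SV}(1) that
$\tau \in E_n(A[T])$. In particular, $\sigma = \tau(1) \in E_n(A)$.
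\end{proof}

\subsection{Cohomology with supports}
We shall use the Nisnevich topology unless another one is indicated. Let
$\sK^{MW}_j$ and $\sK^M_j$ be the Milnor--Witt and Milnor $K$-theory sheaves.
We need two results of Morel on a strictly $\A^1$-invariant sheaf $\sF$ and its
contractions $\sF_{-i}$.

First, the groups $H^*_Z(X,\sF)$ are computed by the Rost--Schmid complex
\cite[Chapter~5]{Morel}. After a choice of local parameters, its term of degree
$i$ is the direct sum of the groups $\sF_{-i}(k(x))$, where $x$ runs over the
points of $Z$ of codimension $i$ in $X$. Second, evaluation on the universal
symbol identifies ${\rm Hom}(\sK^{MW}_j,\sF)$ with $\sF_{-j}(k)$ for $j \ge 1$
\cite[Theorem~3.37]{Morel}.

We say that an integer $m \ge 3$ is {\it admissible} for $X$ if either $k$ is
algebraically closed and $\dim(X) \le m$, or $k$ is a $C_1$ field and
$\dim(X) \le m-1$. The second part of the next lemma is modeled on the
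divisibility result in \cite[\S~6]{FRS}. An argument of the kind used for the
third part occurs in Fasel's work \cite{Fasel} on cancellation.

\begin{lem}\label{lem:Coh}
Let $X$ be a connected smooth affine $k$-scheme, let $Z \subset X$ be the zero
set of a regular function, and let $m$ be admissible for $X$.
\begin{enumerate}
\item
$H^i_Z(X,\sK^{MW}_{m+1}) \to H^i_Z(X,\sK^M_{m+1})$ is an isomorphism for
$i \ge m-1$.
\item
$H^{m-1}_Z(X,\sK^M_{m+1})$ is divisible and $H^m_Z(X,\sK^M_{m+1})$ is
torsion-free.
\item
$H^m_Z(X,\sF)$ is divisible for every strictly $\A^1$-invariant sheaf $\sF$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $F$ be a $C_1$ field and $a, b \in F^\times$. The element $\eta[a][b]$ of
$K^{MW}_1(F)$ depends only on the square classes of $a$ and $b$. Since
$ax^2 + by^2 = z^2$ has a non-trivial solution, we can change $a$ and $b$ by
squares so that $a = 1$, $b = 1$, $b = -a$ or $b = 1-a$. In each case,
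$[a][b] = 0$. Hence the kernel $\eta K^{MW}_{j+1}(F)$ of
$K^{MW}_j(F) \to K^M_j(F)$ vanishes for $j \ge 1$.

The points of $X$ of codimension at least $m-1$ have $C_1$ residue fields, by
Tsen's theorem or because finite extensions of $C_1$ fields are $C_1$. It
follows that the Rost--Schmid complex of the kernel of
$\sK^{MW}_{m+1} \to \sK^M_{m+1}$ vanishes in degrees $\ge m-1$. This proves (1).

Suppose that $\dim(X) \le m-1$. Then all cohomology in degree $m$ vanishes, and
$H^{m-1}_Z(X,\sK^M_{m+1})$ is a quotient of a direct sum of groups $K_2(F)$
with $F$ finite over $k$. These groups are divisible by the Merkurjev--Suslin
theorem, because $F$ is perfect of cohomological dimension at most one. For (2)
and (3), we can therefore assume that $k$ is algebraically closed and
$\dim(X) = m$.

The coniveau spectral sequence identifies the two groups in (2) with the
motivic cohomology groups $H^{2m}_Z(X,\Z(m+1))$ and $H^{2m+1}_Z(X,\Z(m+1))$.
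By the Bockstein sequence, both assertions follow once we show that
\begin{equation}\label{eqn:van}
H^{2m}_Z(X,\Z/\ell(m+1)) = 0
\end{equation}
for every prime $\ell$. If $\ell = {\rm char}(k)$, then
$\Z/\ell(m+1) \simeq \Omega^{m+1}_{X,\log}[-m-1]$ by \cite{GL}, and this sheaf
is zero. Suppose $\ell \neq {\rm char}(k)$, and let $\epsilon$ be the map from
the \'etale site to the Zariski site. We have
$\Z/\ell(m+1) \simeq \tau_{\le m+1}R\epsilon_*\mu_\ell^{\otimes(m+1)}$ by
\cite[Theorem~6.17]{Voe}. Affine open subsets of $X$ have \'etale cohomological
dimension at most $m$, so the truncation can be omitted. The group in
\eqref{eqn:van} then fits into an exact sequence between
$H^{2m-1}_{\text{\rm \'et}}(X \setminus Z,\Z/\ell)$ and
$H^{2m}_{\text{\rm \'et}}(X,\Z/\ell)$. Both vanish, since $X$ and
$X \setminus Z$ are affine and $2m-1 > m$. This proves (2).

The group $H^m_Z(X,\sF)$ is generated by copies of $\sF_{-m}(k)$, one for each
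closed point of $Z$. Every element of $\sF_{-m}(k)$ lies in the image of the
$m$-fold contraction of a morphism $\sK^{MW}_m \to \sF$. So it suffices to
prove (3) for $\sF = \sK^{MW}_m$. Since $K^{MW}_0(k) = \Z$, we have
$H^m_Z(X,\sK^{MW}_m) = \CH_0(Z)$. Every component of $Z$ has dimension at least
$m-1$, so every closed point of $Z$ lies on a closed integral curve in $Z$.
Hence $\CH_0(Z)$ is generated by images of Picard groups of smooth affine
curves. These are quotients of Jacobians and are therefore divisible.
\end{proof}

\subsection{Stability for $\sG_m$}
We now apply Lemma~\ref{lem:Coh} to the endomorphism $\psi$ of $Q_m$ from
\S~\ref{sec:Suslin}.

\begin{prop}\label{prop:Stab}
Let $m$ be admissible for $\Spec(A_f)$.
\begin{enumerate}
\item
The map $\sG_m \to \sG_\infty$ is injective.
\item
An element $\zeta \in \pi_0\Gamma(Q_m)$ is trivial if $\psi_*(\zeta)$ is
trivial.
\end{enumerate}
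\end{prop}
\begin{proof}
The projection $Q_m \to \A^{m+1} \setminus \{0\}$ is an $\A^1$-weak
equivalence, so $Q_m$ is the $m$-fold simplicial suspension of the $(m+1)$-fold
smash power of the multiplicative group. Let $\boldsymbol{\pi}_i$ denote its
$\A^1$-homotopy sheaves. They are strictly $\A^1$-invariant, they vanish for
$i < m$, and $\boldsymbol{\pi}_m = \sK^{MW}_{m+1}$. Moreover, the pointed
homotopy classes of endomorphisms of $Q_m$ form the ring $GW(k)$, which acts on
$\boldsymbol{\pi}_m$ by multiplication (see
\cite[Theorem~6.40, Corollary~6.43]{Morel}).

By \eqref{eqn:beta}, the map $\psi$ covers
$x \mapsto (x_1, \ldots, x_m, x_{m+1}^{m!})$. It therefore acts on
$H^m(\A^{m+1} \setminus \{0\},\sK^M_{m+1}) = \Z$ by $m!$, so its class in
$GW(k)$ has rank $m!$. In particular, $\psi$ induces multiplication by $m!$ on
the quotient $\sK^M_{m+1}$ of $\boldsymbol{\pi}_m$.

If $k$ is algebraically closed, then $GW(k) = \Z$ and $\psi$ is homotopic to
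$m!$ times the identity. By the simplicial suspension theorem
\cite[Theorem~6.61]{Morel}, the sheaf $\boldsymbol{\pi}_i$ agrees with the
$S^1$-stable homotopy sheaf for $i \le 2m-2$. Since $m+1 \le 2m-2$, the map
$\psi$ acts on $\boldsymbol{\pi}_{m+1}$ by $m!$ in this case.

Let $X$ be a connected component of $\Spec(A_f)$ and $Z = V(s) \subset X$,
where $s \in 1+fA$. As $H^i_Z(X,\boldsymbol{\pi}_j) = 0$ for $i > m$, the
Postnikov tower of $Q_m$ gives an exact sequence of groups
\begin{equation}\label{eqn:pi1}
H^m_Z(X,\boldsymbol{\pi}_{m+1}) \to \pi_1\Gamma_Z(X,Q_m) \to
H^{m-1}_Z(X,\boldsymbol{\pi}_m) \to 0
\end{equation}
and a map of pointed sets with trivial kernel
\begin{equation}\label{eqn:pi0}
\pi_0\Gamma_Z(X,Q_m) \to H^m_Z(X,\boldsymbol{\pi}_m).
\end{equation}
Both are compatible with $\psi$. The first group in \eqref{eqn:pi1} vanishes
unless $k$ is algebraically closed. Using Lemma~\ref{lem:Coh}(1), we see that
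$\psi$ acts by $m!$ on all three cohomology groups.

The outer groups in \eqref{eqn:pi1} are divisible by Lemma~\ref{lem:Coh}. Hence
$\psi_*$ is surjective on $\pi_1\Gamma_Z(X,Q_m)$. The target of \eqref{eqn:pi0}
is torsion-free by the same lemma. Hence $\psi_*$ has trivial kernel on
$\pi_0\Gamma_Z(X,Q_m)$. Both properties pass to the product over the components
and to the colimit over $s$. This proves (2), and shows that $\psi_*$ is
surjective on $\pi_1\Gamma(Q_m)$.

The $\A^1$-fiber sequence $SL_m \to SL_{m+1} \to Q_m$ (see
\cite[Chapter~8]{Morel}) yields an exact sequence
\[
\pi_1\Gamma(SL_{m+1}) \xrightarrow{q_*} \pi_1\Gamma(Q_m) \to \sG_m \to
\sG_{m+1}.
\]
Since $\psi_* = q_*\beta_*$ is surjective, so is $q_*$. Hence
$\sG_m \to \sG_{m+1}$ is injective. Every integer larger than $m$ is also
admissible, and (1) follows.
\end{proof}

\section{The stability theorems and their applications}\label{sec:Proofs}
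In this section, we combine Propositions~\ref{prop:K2}, \ref{prop:Patch} and
\ref{prop:Stab} to prove the results stated in the introduction.

\subsection{Paths for Suslin's matrix}
We need one more lemma. It will show that the class attached to a Suslin
element comes from the quadric $Q_n$.

\begin{lem}\label{lem:Path}
Let $R$ be a $k$-algebra, $I$ an ideal in its Jacobson radical and
$u \in Q_n(R,I)$. Then there are a path $\rho \in Q_n(R[T])$ from $*$ to $u$
and an element $\wt{c} \in \St(R[T])$ such that
\[
\phi(\wt{c}) = \beta(\rho), \qquad \wt{c}(0) = 1, \qquad
\wt{c}(1) \in \St(R,I).
\]
\end{lem}
\begin{proof}
Write $u = (x,y)$, and note that $x_{n+1}$ is a unit. Let
$v_1, \ldots, v_{n+1}$ be the standard columns. The matrix with columns
$v_i - x_ix_{n+1}^{-1}v_{n+1}$ for $i \le n$ and last column $y$ is congruent
to $1$ modulo $I$. We scale its first column to make the determinant one, and
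let $g$ be the inverse of the resulting matrix. Then $g \in SL_{n+1}(R,I)$ and
$u = * \cdot g$.

By Lemma~\ref{lem:Radical}(1), we can write
$g = \prod_\nu g_\nu e_{i_\nu j_\nu}(a_\nu)g_\nu^{-1}$, where $a_\nu \in I$ and
each $g_\nu$ is a product of elementary matrices. Let $r$ be the tuple of all
parameters occurring in the $g_\nu$, and let $a = (a_\nu)$. Replacing $r$ and
$a$ by tuples of variables $V$ and $W$, we get a matrix
$G(V,W) \in SL_{n+1}(k[V,W])$ with $G(V,0) = 1$ and $G(r,a) = g$.

By Theorem~\ref{thm:SV}(3), the matrix $\beta(* \cdot G)$ lifts to an element
$C(V,W)$ of $\St(k[V,W])$. After multiplying it by $C(V,0)^{-1}$, which lies in
the kernel of $\phi$, we can assume that $C(V,0) = 1$. Then
$\rho = * \cdot G(r,Ta)$ and $\wt{c} = C(r,Ta)$ have the required properties.
\end{proof}

\subsection{The main results}
We can now carry out the induction described in the introduction.

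\vskip .2cm

{\bf Proof of Theorem~\ref{thm:Main-1}:}
We keep $n \ge 3$ fixed and show, by induction on $d \le n$, that every affine
$k$-algebra $A$ of dimension $d$ is $n$-injective. The induction starts with
the zero ring. By Lemma~\ref{lem:Radical}(3), we can assume that $A$ is
reduced. There is then a non-zero divisor $f \in A$ such that $A_f$ is smooth.
We let
\[
I = \sqrt{fA}, \qquad B = A/I, \qquad R = (1+fA)^{-1}A.
\]
Then $B$ is reduced, $\dim(B) < d$, and $IR$ lies in the Jacobson radical of
$R$. Note that $n$ and $n+1$ are admissible for $\Spec(A_f)$.

Let $\sigma \in SL_n(A) \cap E(A)$. We are free to multiply $\sigma$ by
elements of $E_n(A)$. Since $B$ is $n$-injective by induction, we can assume
that $\sigma \in SL_n(A,I)$. Choose $\gamma \in \St(A)$ with
$\phi(\gamma) = \sigma$. Its image in $\St(B)$ lies in $K_2(B)$. By induction
and Proposition~\ref{prop:K2}, this image lifts to $w_0b$, where
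$w_0 \in H_n(A)$ and $\phi(b) = \beta(u)$ for some $u \in Q_n(A,I)$. We replace
$\gamma$ by $w_0^{-1}\gamma$ and $\sigma$ by $\phi(w_0)^{-1}\sigma$. We then
have
\begin{equation}\label{eqn:gb}
\gamma b^{-1} \in \St(A,I).
\end{equation}
Since $\beta(u) \equiv 1$ modulo $I$, we still have $\sigma \in SL_n(A,I)$.

We now work over $R$. Let $\rho$ and $\wt{c}$ be given by Lemma~\ref{lem:Path}
for $u$, and put
\[
c = \wt{c}(1), \qquad w = \gamma b^{-1}c \in \St(R).
\]
Then $\phi(w) = \sigma$, and $w \in \St(R,IR)$ by \eqref{eqn:gb}. By
Lemma~\ref{lem:Radical}(1), the matrix $\sigma$ also has a lift in
$H_n(R) \cap \St(R,IR)$. The two lifts differ by an element of
$K_2(R) \cap \St(R,IR)$. Lemma~\ref{lem:Radical}(2) therefore shows that
$w \in H_n(R)$. We choose $\wt{w} \in H_n(R[T])$ with $\wt{w}(0) = 1$ and
$\wt{w}(1) = w$. Then $p = \phi(\wt{w})$ is a path in $E_n(R[T])$ from $1$ to
$\sigma$. By Proposition~\ref{prop:Patch}, it remains to show that
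$[\sigma,p] = 1$ in $\sG_n$.

Since $\gamma$ and $b$ are defined over $A$, Lemma~\ref{lem:Class} gives
\[
[\sigma,w] = [\sigma,\gamma]\,[\beta(u),b]^{-1}\,[\beta(u),c] = [\beta(u),c]
\]
in $\sG_\infty$. The left side is the image of $[\sigma,p] \in \sG_n$. The
right side is the image of $\beta_*(\zeta) \in \sG_{n+1}$, where
$\zeta = [u,\rho] \in \pi_0\Gamma(Q_n)$. Proposition~\ref{prop:Stab}(1) now
implies that
\begin{equation}\label{eqn:key}
[\sigma,p] = \beta_*(\zeta) \quad \mbox{in} \ \sG_{n+1}.
\end{equation}

We apply $q_*$ to this identity. As $q$ is constant on $SL_n$, we find that
$\psi_*(\zeta)$ is trivial. Hence $\zeta$ is trivial by
Proposition~\ref{prop:Stab}(2). It follows from \eqref{eqn:key} that
$[\sigma,p]$ dies in $\sG_{n+1}$. Using Proposition~\ref{prop:Stab}(1) once
more, we get $[\sigma,p] = 1$ in $\sG_n$.
$\hfill \square$

\vskip .3cm

{\bf Proof of Theorem~\ref{thm:Main-2}:}
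The surjectivity is the theorem of Bass recalled in the introduction. For the
injectivity, we can assume that $A$ is reduced, and we choose $f$, $I$, $B$ and
$R$ as above. This is possible because $k$ is perfect. The integers $n$ and
$n+1$ are again admissible for $\Spec(A_f)$. We now have $\dim(B) \le n-2$. By
Theorem~\ref{thm:Classical}, the ring $B$ is $n$-injective and
$K_2(B) \subset H_n(B)$. We therefore obtain \eqref{eqn:gb} with $b = 1$ and
$u = *$, without using induction or Proposition~\ref{prop:K2}. The rest of the
previous proof applies unchanged.
$\hfill \square$

\subsection{The applications}
We finally deduce the two corollaries.

\vskip .2cm

{\bf Proof of Corollary~\ref{cor:Rel}:}
Let $D = A \times_{A/I} A$. It is finite over its diagonal subring $A$, so it
is an affine $k$-algebra of dimension $d$. Let
$\sigma \in SL_n(A,I) \cap E(A,I)$, and write it as a product of conjugates
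$ge_{ij}(a)g^{-1}$ with $g \in E(A)$ and $a \in I$. Lifting $g$ to $(g,g)$ and
$a$ to $(0,a)$, we see that $(1,\sigma) \in SL_n(D) \cap E(D)$. Since $D$ is
$n$-injective, we can write
\[
1 = \prod_\nu e_{i_\nu j_\nu}(a_\nu), \qquad
\sigma = \prod_\nu e_{i_\nu j_\nu}(a'_\nu)
\]
with $i_\nu, j_\nu \le n$ and $a_\nu \equiv a'_\nu$ modulo $I$. The two
products agree in $E_n(A)/E_n(A,I)$, which proves (1).

A commutator in $GL_n(A)$ lies in $SL_n(A) \cap E(A)$ by the Whitehead lemma,
and hence in $E_n(A)$. Since $E_n(A)$ is perfect, (2) follows.
$\hfill \square$

\vskip .3cm

{\bf Proof of Corollary~\ref{cor:Vas}:}
By \cite[\S~5]{SV} (see also the proof of \cite[Corollary~3.5]{RvdK}), the
Vaserstein symbol of a ring $A$ is bijective if $E_r(A)$ acts transitively on
${\rm Um}_r(A)$ for all $r \ge 5$ and $SL_4(A) \cap E(A) = E_4(A)$. The first
condition holds by \cite{Bass} because $\dim(A) = 3$. The second is the case
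$n = 4$ of Theorem~\ref{thm:Main-2}.
$\hfill \square$

\end{document}
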